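\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}

\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\Mb{\overline{\mathcal M}}
\def\vir{\mathrm{vir}}
\def\even{\mathrm{even}}
\def\KR{\mathrm{KR}}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sing}{Sing}

\title{Smoothness of Stein spaces with subcritical contact boundary}
\author{Claude}
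\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McLean asked whether a normal isolated singularity must be smooth if its link is
the standard contact sphere. He proved this in dimension 3, and de Fernex and Tu
proved it under a reducedness assumption on the normalized blow-up. We replace
the singularity by an arbitrary normal Stein domain, and the sphere by an
arbitrary subcritically fillable contact manifold. We show that, in every
dimension, such a domain is smooth if and only if every germ of a proper
subvariety has zero rational homology class in the link of its base point. This
condition cannot be omitted in any dimension greater than 2. The theorem contains
a positive answer to McLean's question. It also shows that a strongly pseudoconvex
CR manifold of dimension at least 5, with subcritically fillable contact
structure, bounds a Stein manifold exactly when certain Kohn--Rossi groups vanish.
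\end{abstract}

\maketitle

\section{Introduction}

Consider a normal complex analytic variety $X$ of dimension $n \ge 2$, and a point
$x$ that has a smooth punctured neighborhood. In a local embedding, a small sphere
around $x$ meets $X$ in a closed manifold $L$, the \emph{link} of $x$. The complex
tangencies form a contact structure on $L$ that depends only on the germ
\cite{Var80}. Mumford proved that a point of a normal surface is smooth as soon as
$L$ is a sphere \cite{Mum61}. Brieskorn's examples \cite{Bri66} show that topology
is not enough for $n \ge 3$, and this leads to the following problem.

\begin{question}[\cite{McL16}]
\label{q:McL}
If $L$ is contactomorphic to the standard contact sphere, is $X$ smooth at $x$?
\end{question}

\begin{thm}[\cite{McL16,dFT16}]
\label{t:known}
The answer is positive if $n=3$. It is positive in every dimension if some
component of the exceptional divisor of the normalized blow-up of $x$ is
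generically reduced.
\end{thm}

The first statement is due to McLean and the second to de Fernex and Tu. McLean
shows that the minimal log discrepancy $\mld_x(X)$ equals $n$, and both results
then follow from cases of Shokurov's conjecture that $\mld_x(X) \le n$, with
equality only at smooth points \cite{Sho02}. The inequality has since been proved
by Li and Zhou for isolated Fano cones \cite{LZ25} and by Landi in general
\cite{Lan26}. Neither paper settles the case of equality.

In this paper the given contact manifold need not be a sphere, and it need not be
close to the singularities. By a \emph{singular Liouville domain} we mean a compact
connected space $X$ obtained from a Liouville cobordism $W$ by attaching, to each
component of the negative boundary, a small closed neighborhood of a normal
isolated singularity whose cooriented link is that component. The main examples are
the normal Stein domains with smooth strongly pseudoconvex boundary.

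A contact manifold is \emph{split} if it is the contact boundary of
$\widehat V \times \C$, where $\widehat V$ is the completion of a connected
Liouville domain. The standard sphere is split. By a theorem of Cieliebak, so is the
boundary of every subcritical Stein domain (see \cite[Section~14.4]{CE12}). For
quotient singularities, Gironella and Zhou proved the following.

\begin{thm}[{\cite[Theorem~C]{GZ21}}]
\label{t:GZ}
Every exact orbifold filling of a split contact manifold is smooth.
\end{thm}

For arbitrary singularities this fails in every dimension $n \ge 3$
(Example~\ref{e:scroll}). Our main result identifies the obstruction. An irreducible
analytic germ $S \subset (X,x)$ of positive dimension and codimension $p$ cuts a
cycle on the link, whose Poincar\'e dual we denote by $[S] \in H^{2p}(L;\Q)$. We call
$S$ \emph{essential} if $[S] \ne 0$. The germ $(X,x)$ itself is always essential.

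\begin{thm}
\label{t:main}
Let $X$ be a normal Stein domain, or more generally a singular Liouville domain, of
dimension $n \ge 2$, and assume that its contact boundary is split. Then $X$ is smooth
if and only if no germ of a proper subvariety at a singular point of $X$ is essential.
\end{thm}

\begin{cor}
\label{c:main}
Let $n \ge 2$.
\begin{enumerate}
\item
A singular Liouville domain with split boundary is smooth if the links of its
singular points are rational homology spheres.
\item
A normal Stein domain $X$ with split boundary is smooth if
$H^{2p}(\partial X;\Q)$ and $H^{2p+1}(X;\Q)$ vanish for $0<p<n/2$. In particular, every
contractible normal Stein domain bounded by the standard contact sphere is smooth.
\item
A normal isolated singularity is smooth if and only if its link is a rational
homology sphere and is contactomorphic to a hypersurface of contact type in $\C^n$.
\end{enumerate}
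\end{cor}

Part (1) contains Theorem~\ref{t:GZ}. Each of the three parts contains a positive
answer to Question~\ref{q:McL}, and hence Theorem~\ref{t:known}.

The theorem also applies to the complex Plateau problem. Yau showed that Kohn--Rossi
cohomology decides whether a CR manifold of dimension at least $5$ has a smooth Stein
filling, provided the filling is a hypersurface \cite{Yau81}. In higher codimension
other invariants are needed (see \cite{DGY16,dF18}). For split contact structures,
Kohn--Rossi cohomology suffices in every codimension.

\begin{thm}
\label{t:CR}
Let $M$ be a compact connected strongly pseudoconvex CR manifold of dimension
$2n-1 \ge 5$ whose contact structure is split. Then $M$ bounds a Stein manifold if and
only if $H^{p,p}_\KR(M) = 0$ for $0<p<n/2$.
\end{thm}

All of this follows from a statement about minimal log discrepancies.

\begin{thm}
\label{t:mld}
Let $X$ be a numerically $\Q$-Gorenstein singular Liouville domain of dimension
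$n \ge 2$ with split boundary, and let $x$ be the center of one of the attached
neighborhoods. Then $\mld_x(X)$ is the dimension of an essential germ at $x$. In
particular it is an integer, and
\[
n/2 < \mld_x(X) \le n.
\]
Moreover, $\mld_x(X) = n$ if and only if $X$ is smooth at $x$.
\end{thm}

The proof compares two classes in the quantum cohomology of a resolution of $x$. The
first, $\phi$, counts deformations of an arc through $x$. These deformations are
parameterized by a germ $Z$, and they define a finite map $Z \times (\C,0) \to (X,x)$.
The second, $\psi$, counts spheres that come from the splitting of the boundary. We
compute $\phi * \psi$ in two ways, and find that the image of the finite map has
nonzero class in the link. If the map is surjective, the same computation shows that
its degree divides $1$. The germ $(X,x)$ is then a product, and hence is smooth. We
use neither McLean's index theorem nor any known case of Shokurov's conjecture.

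Several ideas are borrowed. Closing up a disc transverse to an exceptional divisor
into a rigid sphere is a step in \cite{McL16}, and $Z$ is an analytic version of the
finite dimensional model of an arc in \cite{GK00}. The spheres that define $\psi$ are
those of the Eliashberg--Floer--McDuff theorem \cite{McD91} and its extensions
\cite{OV12,BGZ19}. The comparison of the two classes imitates the use of the unit in
Viterbo functoriality. The divisibility argument is analogous to the way isotropy
groups are bounded in \cite{GZ21}.

We have not been able to decide in general whether the condition on essential germs
can be omitted when the boundary is the standard sphere. The last section records
what our results say about this.

\section{Counting spheres through the exceptional divisor}

Cohomology has rational coefficients unless otherwise stated. Let $X$ be a singular
Liouville domain, and let $x_1,\dots,x_k$ be the centers of the attached neighborhoods.
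Some of them may be smooth points. By blowing up ideals cosupported at these points, we
obtain a resolution $\pi \colon Y \to X$ whose fiber over each $x_l$ is a simple normal
crossing divisor. Let $E_i$, for $i \in I$, be the components of these fibers, and let
$E$ be their union. Fix positive integers $b_i$ such that $-\sum b_iE_i$ is
$\pi$-ample. Represent this divisor by a closed $(1,1)$-form $\vartheta$ that is
supported near $E$ and positive along $E$.

Fix one of the points, $x$, and write $D = \pi^{-1}(x) = \bigcup_{i \in I_x} E_i$. Let
$N$ be the preimage of the attached neighborhood of $x$, so that $\partial N = L$. If
$z$ denotes the coordinates of the local embedding, then
\[
\omega_N = \pi^* dd^c|z|^2 + \epsilon\vartheta
\]
is a K\"ahler form on $N$ for small $\epsilon>0$. We identify $H^*(N,L)$ with
$H^*(N,N \setminus D)$, and write $\langle\ ,\ \rangle$ for its perfect pairing with
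$H^*(N)$. By a theorem of Goresky and MacPherson (see \cite[Section~1]{Ste83}),
\begin{equation}
\label{eq:GM}
H^m(N) \to H^m(L) \ \text{ is onto for $m<n$ and zero for $m \ge n$.}
\end{equation}
The class $[S]$ of a germ is the restriction of the class of its strict transform.
Hence \emph{every essential germ has dimension greater than $n/2$.}

We say that $X$ is \emph{numerically $\Q$-Gorenstein} at $x$ if $c_1(N)|_L = 0$; this
agrees with the usual notion \cite[Lemma~3.3]{McL16}. In this case there are unique
rational numbers $a_i$, the \emph{log discrepancies}, such that
\begin{equation}
\label{eq:K}
-c_1(N) = \sum_{i \in I_x} (a_i-1)[E_i] \quad\text{in } H^2(N).
\end{equation}
If they are all nonnegative, then $\mld_x(X) = \min_{i \in I_x} a_i$.

For a two-dimensional homology class $A$ we set
\[
c(A) = (E_i \cdot A)_{i \in I} \in \Z^I, \qquad d(A) = -\sum_i b_i\,(E_i \cdot A).
\]
Thus $d$ is positive on nonconstant curves in $E$, and $\omega_N = \epsilon d$ on
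$H_2(N)$. Let $\Lambda$ be the ring of formal sums $\sum_{c \in \Z^I} r_c q^c$, with
$r_c \in \Q$, that have only finitely many terms with $-\sum b_ic_i$ below any given
bound. We write $q^A$ for $q^{c(A)}$, and $e_i$ for the standard basis of $\Z^I$.

Let $T$ be a symplectic $2n$-manifold with a tame almost complex structure, and let
$\Mb_m(T,A)$ be the space of genus zero stable maps of class $A$ with $m$ marked points.
It carries a virtual fundamental class of complex dimension $c_1(A)+n-3+m$, against
which compactly supported \v Cech cohomology classes can be integrated. We use the
following standard properties; see \cite{FO99}, or \cite{HS24,Hir23} for a treatment by
global Kuranishi charts.
\begin{itemize}
\item
On an open set of stable maps, the virtual class depends only on the almost complex
structure near their images. On the set of regular simple spheres it is the fundamental
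class, with the complex orientation if the structure is integrable.
\item
The fundamental class axiom and the divisor axiom hold.
\item
The splitting axiom holds: the pull-back of a boundary point of $\Mb_{0,4}$ is the sum,
over $A = A_0+A_1$, of the fiber products over $T$ of the virtual classes of
$\Mb_3(T,A_0)$ and $\Mb_3(T,A_1)$.
\end{itemize}
These properties are usually stated for closed $T$, an assumption that serves to make
the moduli spaces compact. The constructions take place in a neighborhood of a compact
set of stable maps, and so they apply whenever the integrand has compact support. All
our integrands do.

Every nonconstant holomorphic sphere in $N$ lies in $D$, so $\Mb_3(N,B)$ is compact for
$B \ne 0$. The three-point invariants, weighted by $q^B$, deform the cup product to a
commutative product $*$ on $H^\even(N;\Lambda)$ with unit $1$. They also define
$\alpha * \kappa \in H^\even(N,L;\Lambda)$ for $\kappa \in H^\even(N,L)$, and their
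symmetry gives
\begin{equation}
\label{eq:Frob}
\langle \theta * \alpha, \kappa\rangle = \langle \theta, \alpha * \kappa \rangle .
\end{equation}

\begin{defi}
Suppose that $T$ contains, as an open complex submanifold, a neighborhood in $Y$ of
either $D$ or $E$. We call this divisor the \emph{exceptional set} of $T$. Let
$F \subset T$ be a properly embedded cooriented submanifold of real codimension $2$ with
trivial normal bundle, disjoint from the exceptional set. The \emph{degree} of a class
$A$ is $F \cdot A$. We call $(T,F)$ a \emph{test manifold} if:
\begin{enumerate}
\item[(T1)]
every nonconstant holomorphic sphere not contained in the exceptional set has positive
degree;
\item[(T2)]
for every $d_0$, the stable maps of degree one with $d(A) \le d_0$ that meet $D$ form a
compact space.
\end{enumerate}
\end{defi}

A holomorphic sphere of degree one will be called a \emph{line}. Lines are simple, and
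satisfy $E_i \cdot A \ge 0$ for all $i$. By (T1), a stable map of degree one consists of
a line, constant components, and components in the exceptional set. By (T2), we can
define $\theta_T \in H^\even(N;\Lambda)$ by
\[
\langle \theta_T, \kappa \rangle = \sum_{F \cdot A = 1} q^A
\int_{[\Mb_1(T,A)]^\vir} \ev^*\kappa,
\qquad \kappa \in H^*(N,L) = H^*(T,T \setminus D).
\]

\begin{lem}
\label{l:WDVV}
Let $(T,F)$ be a test manifold, and suppose that $\alpha \in H^\even(N) = H^\even(D)$
extends to a class $\tilde\alpha$ on $T$ with $\tilde\alpha|_F = 0$. Then
$\theta_T * \alpha = 0$.
\end{lem}

\begin{proof}
Let $\kappa \in H^\even(T,T \setminus D)$. The assumptions give
\begin{equation}
\label{eq:zero}
[F] \cup [F] = 0, \qquad \tilde\alpha \cup [F] = 0, \qquad \kappa \cup [F] = 0,
\end{equation}
where the last equality holds in $H^*(T,T \setminus D)$. For $A$ of degree one, the class
\[
\ev_1^*\tilde\alpha \cup \ev_2^*\kappa \cup \ev_3^*[F] \cup \ev_4^*[F]
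\]
has compact support in $\Mb_4(T,A)$. Its integrals over the pull-backs of the boundary
points $(12|34)$ and $(13|24)$ are equal.

In every term of the splitting axiom, one side has degree zero. This side is either
constant or contained in the exceptional set. If it carries the third or the fourth
marked point, then the term vanishes: by \eqref{eq:zero} in the first case, and because
$F$ misses the exceptional set in the second. So the integral over $(13|24)$ is zero. In
the surviving terms of $(12|34)$, the side of degree zero carries the first two points.
Summing over $A$ with weight $q^A$, and using the divisor axiom twice, we get
\[
0 = \sum_{F \cdot A_1 = 1} q^{A_1} \int_{[\Mb_3(T,A_1)]^\vir}
\ev_1^*(\alpha * \kappa) \cup \ev_2^*[F] \cup \ev_3^*[F]
= \langle \theta_T, \alpha * \kappa \rangle .
\]
Since $\kappa$ is arbitrary, the lemma follows from \eqref{eq:Frob}.
\end{proof}

\section{Deformations of an arc}

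This section is local, and does not use the boundary of $X$. Assume that $X$ is
numerically $\Q$-Gorenstein at $x$. We call an index $j \in I_x$ \emph{admissible} if,
for every nonzero vector $(c_i)_{i \in I_x}$ of nonnegative integers,
\begin{equation}
\label{eq:adm}
\sum b_ic_i < b_j \quad\Longrightarrow\quad \sum c_i(a_i-1) \ge a_j-1 .
\end{equation}

\begin{prop}
\label{p:phi}
Let $j$ be admissible. There are a class $\phi \in H^\even(N;\Lambda)$, a reduced
pure-dimensional germ $Z$, and a finite map $g \colon Z \times (\C,0) \to (X,x)$ with the
following properties, where $S$ denotes the cycle $g_*[Z \times (\C,0)]$.
\begin{enumerate}
\item $\phi * \alpha = 0$ for every $\alpha \in H^\even(N)$ of positive degree.
\item The coefficient of $q^{e_j}$ in $\langle \phi, [E_j] \rangle$ is $1$.
\item $\phi|_L = [S]$.
\item The dimension of $S$ is either $a_j$ or $1$.
\end{enumerate}
\end{prop}

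We obtain $\phi$ from a test manifold. Choose coordinates
$(s,y) \in \C \times \C^{n-1}$ around a compact set $P = \{|s| \le 3,\ |y| \le 2\}$ in the
interior of $N$, such that $P \cap E_j = \{s=0\}$ and $P$ meets no other $E_i$. Let
$N_\eta = \pi^{-1}\{|z|<\eta\}$, and fix $\eta_0<1$ so small that
$N_{\eta_0} \cap P \subset \{|s|<1\}$. Let $h$ lie in the open unit ball of the Banach
space of continuous maps $\{|s| \le 3\} \to \C^{n-1}$ that are holomorphic in the interior.
For $0<\eta \le \eta_0$ put
\begin{align*}
U_\eta &= N_\eta \cup \{(s,y) \in P \mid |s|<3,\ \max(1,|s|)\,|y-h(s)|<\eta\},\\
C_\eta &= \{(\sigma,w) \in \C \times \C^{n-1} \mid |\sigma|<1/2,\ |w|<\eta\}.
\end{align*}
Glue these manifolds over $2<|s|<3$ by
\[
\sigma = 1/s, \qquad w = s\,(y-h(s)).
\]
The graph of the gluing is closed in $U_\eta \times C_\eta$, so the result is a Hausdorff
complex manifold $T_\eta$. Let $F = \{\sigma=0\}$. The discs $\{y = h(s)\}$ and $\{w=0\}$
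form a line $\Gamma$, with normal bundle $\O(-1)^{\oplus(n-1)}$ and $c(\Gamma) = e_j$. As
$\eta \to 0$, the $T_\eta$ form a basis of neighborhoods of the compact set $D \cup \Gamma$.

Let $u$ be a nonconstant holomorphic sphere in $T_\eta$. The function $\sigma \circ u$ is
a proper map from $u^{-1}(C_\eta)$ to the disc $\{|\sigma|<1/2\}$, and its degree is the
degree of $u$. If the degree is zero, then $u$ lies in $U_\eta$ and hence in $D$. This
proves (T1). If $u$ is a line, then its part in $C_\eta$ is a graph over the disc. A line
therefore has a unique parameterization by $t \in \P^1$ with $s \circ u = t + O(1/t)$ at
$t = \infty$, and we always use this one.

By the Mayer--Vietoris sequence, the class of a line is $\Gamma + B$ with
$B \in H_2(U_\eta)$. By \eqref{eq:K}, a line with intersection numbers $c_i$ thus has
expected dimension
\begin{equation}
\label{eq:vdim}
c_1(\Gamma+B) + n - 3 = c_1(B) = (a_j-1) - \sum c_i(a_i-1).
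\end{equation}

\begin{lem}
\label{l:regular}
For generic $h$, every line in $T_{\eta_0}$ is regular.
\end{lem}

\begin{proof}
Let $u$ be a line, and let $\mathcal T$ be the pull-back of the tangent bundle. By the
Sard--Smale theorem, it suffices to show that the variations of the gluing obtained by
moving $h$ span $H^1(\P^1,\mathcal T)$.

We compute this group from the cover by the discs $u^{-1}(U_{\eta_0})$ and
$u^{-1}(C_{\eta_0})$, which meet in the annulus $2<|s|<3$. A cocycle tangent to $u$ is a
coboundary, since $H^1(\P^1,T_{\P^1}) = 0$. Hence every class is represented by a field
$v(s)\cdot\partial_y$ on the annulus. As $\partial_y = s\,\partial_w$, the part of $v$
with negative powers of $s$ extends over $u^{-1}(C_{\eta_0})$. The remaining part is a
limit of polynomials. Since $H^1$ is Hausdorff and finite dimensional, it is spanned by
the cocycles with $v$ polynomial. Up to sign, such a cocycle is the variation obtained by
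moving $h$ in the direction $v$.
\end{proof}

We fix such an $h$. For small $\eta$, the manifold $T_\eta$ has a K\"ahler form $\omega$
that is cohomologous to $\omega_N$ on $U_\eta$. To see this, write $\omega_N = dd^c\rho$
on $P$. Let $\chi(|s|)$ be a cut-off function equal to $1$ for $|s| \le 4/3$ and to $0$
for $|s| \ge 5/3$. Let $\chi'(|s|) \ge 0$ be equal to $0$ for $|s| \le 1$ and to $1$ for
$|s| \ge 4/3$. Let $\nu$ be a rotation invariant $2$-form on the $s$-sphere that is zero
for $|s| \le 1$ and positive elsewhere. Set $\omega = \omega_N$ on $N_\eta$, and
\[
\omega = dd^c(\chi\rho) + K_1\nu + K_2\,dd^c(\chi'|w|^2)
\]
near $\Gamma$. For large $K_1$ this form is positive on the tangent bundle of $\Gamma$.
If $K_2$ is then taken large, it is positive definite at all points of $\Gamma$, and so on
$T_\eta$ for small $\eta$.

Let $\overline T_\eta$ be the complex space obtained by contracting $D$ to $x$. Lines in
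$T_\eta$ correspond bijectively to maps $\P^1 \to \overline T_\eta$ of degree one,
parameterized as above. These maps form a reduced complex space $Z_\eta$, with the
topology of uniform convergence, and the evaluation map
$g \colon Z_\eta \times \P^1 \to \overline T_\eta$ is holomorphic \cite{Dou66}. Let
$\gamma \in Z_\eta$ be the point given by $\Gamma$.

\begin{lem}
\label{l:thin}
The spaces $Z_\eta$ form a basis of neighborhoods of $\gamma$. For small $\eta$, the only
line in $T_\eta$ that meets $D$ is $\Gamma$.
\end{lem}

\begin{proof}
Let $u_m \ne \Gamma$ be lines in $T_{\eta_m}$, with $\eta_m \to 0$. A line with
intersection numbers $c_i$ has area
\[
\omega(\Gamma) + \epsilon\Big(b_j - \sum b_ic_i\Big) \le \omega(\Gamma) + \epsilon b_j .
\]
By Gromov compactness, a subsequence converges to a stable map of degree one in
$D \cup \Gamma$. The limit is $\Gamma$ with a tree in $D$ attached at $t=0$. The tree is
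not empty, because $\Gamma$ is rigid. Its class $B$ has $d(B)>0$, so
\begin{equation}
\label{eq:less}
\sum b_i\,(E_i \cdot u_m) < b_j
\end{equation}
for large $m$ in the subsequence. The maps $u_m$ converge to $\Gamma$ on compact subsets
of $\P^1 \setminus \{0\}$. Applying the maximum principle to $z \circ \pi \circ u_m$ on
$|t| \le 1$, we see that they converge uniformly to $\gamma$ as maps to
$\overline T_{\eta_0}$. This proves the first assertion. It also proves that, for small
$\eta$, every line other than $\Gamma$ satisfies \eqref{eq:less}.

If such a line meets $D$, then its expected dimension is at most zero, by \eqref{eq:adm}
and \eqref{eq:vdim}. By Lemma~\ref{l:regular}, there are only countably many such lines.
On the other hand, the maps whose image contains $x$ form an analytic subset of $Z_\eta$,
namely the image of $g^{-1}(x)$ under the proper projection. This subset is therefore
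discrete. By the first assertion, it reduces to $\gamma$ when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:phi}]
Fix $\eta$ as in Lemma~\ref{l:thin} and write $T = T_\eta$. Every stable map of degree one
that meets $D$ consists of $\Gamma$ and components in $D$. Hence (T2) holds, and $(T,F)$ is
a test manifold. We set $\phi = \theta_T$.

The set $C_\eta$ is contractible, and $U_\eta \cap C_\eta$ has the homotopy type of a
circle. So the restriction to $U_\eta$ of a class of positive even degree on $N$ extends to
$T$, and the extension vanishes on $F$. Lemma~\ref{l:WDVV} gives (1). If a stable map of
class $\Gamma+B$ meets $D$ and $c(\Gamma+B) = e_j$, then $d(B) = 0$, so it has no
nonconstant component in $D$. Since $\Gamma$ is regular and $E_j \cdot \Gamma = 1$, we
get (2).

Let $Z$ be the germ of $Z_\eta$ at $\gamma$. Lines other than $\Gamma$ are regular and miss
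$D$, so $Z_\eta \setminus \{\gamma\}$ is empty or a manifold of dimension $a_j-1$. Hence $Z$
is a point or has pure dimension $a_j-1$. As $g^{-1}(x) = \{(\gamma,0)\}$, the map $g$
restricts to a finite map from a neighborhood $\Omega$ of $(\gamma,0)$ to a small
neighborhood $X' = \{|z|<\eta'\}$ of $x$. This gives (4).

Contracting the components in $D$ defines a map $\Mb_1(T,A) \to Z_\eta \times \P^1$. It is
continuous by the maximum principle, as in Lemma~\ref{l:thin}, and it is proper by Gromov
compactness. The preimage $\mathcal M_A$ of $\Omega$ is an open set that contains
$\ev^{-1}(D)$, and $\ev \colon \mathcal M_A \to \pi^{-1}(X')$ is proper. Thus $\phi$ is
Poincar\'e dual, in $\pi^{-1}(X')$, to the Borel--Moore class
\[
\sum_A q^A \ev_*[\mathcal M_A]^\vir .
\]
Over $X' \setminus \gamma(\P^1)$, the union of the $\mathcal M_A$ consists of regular pointed
lines that miss $D$. There it coincides with $\Omega$, and $q^A = 1$. Hence $\phi$ and $[S]$
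have the same restriction to $X' \setminus \gamma(\P^1)$.

The curve we removed has real codimension $2n-2$ in $X' \setminus \{x\} \simeq L$. So this
restriction is injective in degrees at most $2n-3$, and in particular in degrees less than
$n$. In the other degrees, $\phi|_L$ and $[S]$ both vanish by \eqref{eq:GM}. This proves (3).
\end{proof}

\section{Proof of Theorem~\ref{t:mld}}

The splitting of the boundary provides a second test manifold.

\begin{prop}
\label{p:psi}
Let $X$ be as in Theorem~\ref{t:mld}. There is a class $\psi \in H^\even(N;\Lambda)$ with
the following properties.
\begin{enumerate}
\item The component of $\psi$ in $H^0(N;\Lambda)$ is $1$.
\item $\psi * \alpha = 0$ for every $\alpha \in H^\even(N)$ with $\alpha|_L = 0$.
\item Assume that $a_i>1$ for all $i \in I$ and that $\min_{i \in I_x} a_i = n$. Among the
indices $j \in I_x$ with $a_j = n$, choose one with $b_j$ maximal. Then the coefficient of
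$q^{e_j}$ in $\langle \psi,[E_j] \rangle$ is an integer.
\end{enumerate}
\end{prop}

\begin{proof}
After rescaling the Liouville form of $W$ and inserting pieces of the symplectizations of
the links, we can glue it to the forms $d^c|z|^2$ around the points $x_l$. The result pulls
back to a $1$-form $\lambda$ on $Y$, and $\omega = d\lambda + \epsilon\vartheta$ is
symplectic.

Identify $\partial X$ with the contact boundary of $\widehat V \times \C$. We may assume
that coorientations agree, by changing the sign of the Liouville form of $\widehat V$ and
conjugating $\C$ if necessary. There is then a compact domain
$K \subset \widehat V \times \C$ whose boundary, with its induced contact form, is
$(\partial X,\lambda)$. Let $r$ be the radial coordinate on the end of $\widehat V$. Choose
$R$ and a closed disc $\Delta \subset \C$ such that $K$ lies in the interior of
$\{r \le R\} \times \Delta$. We identify a larger open disc symplectically with the
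complement of $\infty$ in a sphere $\P^1$ of area $R'$, and set
\[
T = Y \cup \big((\widehat V \times \P^1) \setminus K\big), \qquad
F = \widehat V \times \{\infty\}.
\]

Choose a compatible almost complex structure on $T$ that is the given complex structure over
the attached neighborhoods. Outside $\{r \le R\} \times \Delta$, we take it to be the product
of the complex structure of $\P^1$ and a structure on $\widehat V$ that is cylindrical for
$r \ge R$. A line that meets $E$ is simple and crosses the interior of $W$. After a generic
perturbation there, all such lines are regular \cite[Chapter~3]{MS12}.

The form $\omega - \epsilon\vartheta$ is exact on $T \setminus F$, so its class is a multiple
of $[F]$. Evaluating on a fiber $\{v\} \times \P^1$ gives
\begin{equation}
\label{eq:area}
\omega(A) = R'\,(F \cdot A) + \epsilon\, d(A).
\end{equation}
A nonconstant sphere not contained in $E$ has $d(A) \le 0$, and therefore has positive
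degree. This is (T1).

Suppose that a sphere enters the region $r>R$. By the maximum principle it lies in a level
set of $r$. Its projection to the exact manifold $\widehat V$ is then constant, so it lies in
a fiber. It follows that a stable map of degree one either is a fiber, or stays in the compact
complement of $\{r>R\}$. By \eqref{eq:area} and Gromov compactness, (T2) holds and the maps
$\ev \colon \Mb_1(T,A) \to T$ are proper.

Set $\psi = \theta_T$. It is the restriction to $N$ of the Poincar\'e dual of
$\sum q^A \ev_*[\Mb_1(T,A)]^\vir$. As $T$ is connected, the component of degree zero can be
computed at a point with $r>R$. The only stable map of degree one through that point is a
fiber, which is regular and has $q^A = 1$. This proves (1). A class $\alpha$ with
$\alpha|_L = 0$ lifts to $H^*(N,L)$ and extends by zero to $T$, so (2) follows from
Lemma~\ref{l:WDVV}.

By the divisor axiom, the coefficient in (3) is the sum of the degrees of
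$[\Mb_0(T,A)]^\vir$ over the classes $A$ of degree one, with $c(A) = e_j$, whose expected
dimension is zero. A stable map of such a class consists of a line of class $A'$ and
components in $E$ of total class $B$. Write $c(A') = (c_i)$, so that $c_i \ge 0$. The part of
$B$ that lies in $D$ has $d \ge 0$, which means that
\[
\sum_{i \in I_x} b_ic_i \ge b_j .
\]
So $c_i>0$ for some $i \in I_x$. In particular the line is regular, and its expected dimension
is nonnegative. By \eqref{eq:K}, applied at all the points $x_l$, this dimension is
\[
-c_1(B) = (n-1) - \sum_{i \in I} c_i(a_i-1).
\]
Now $a_i-1$ is positive for all $i$, and is at least $n-1$ for $i \in I_x$. It follows that
$c(A') = e_{j'}$ for some $j' \in I_x$ with $a_{j'} = n$. Then $d(B) = b_{j'} - b_j \le 0$, so
there are no components in $E$. Thus $\Mb_0(T,A)$ is a finite set of regular simple spheres,
and its virtual degree is a signed count of them.
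\end{proof}

We now compare the two classes.

\begin{lem}
\label{l:compare}
Let $j \in I_x$ be admissible, and let $\phi$ and $S$ be as in Proposition~\ref{p:phi}. Then
$S$ has dimension $a_j$, and one of its components is essential. If $a_j = n$, then
$\phi = \delta\psi$, where $\delta$ is the degree of $g$.
\end{lem}

\begin{proof}
Suppose that $[S] = \delta \cdot 1$ in $H^*(L)$ for some integer $\delta$, possibly zero. Then
$\phi - \delta$ restricts to zero on $L$, so $\psi * (\phi-\delta) = 0$ by
Proposition~\ref{p:psi}(2). The class $\psi - 1$ has no component of degree zero, so
$\phi * (\psi-1) = 0$ by Proposition~\ref{p:phi}(1). Therefore
\[
\phi = \phi * \psi = \delta\psi .
\]
Since $\phi \ne 0$ by Proposition~\ref{p:phi}(2), we cannot have $\delta = 0$. This shows that
$[S] \ne 0$ in all cases, so some component of $S$ is essential. Hence $\dim S > n/2 \ge 1$, and
$\dim S = a_j$ by Proposition~\ref{p:phi}(4). If $a_j = n$, then $[S] = \deg(g) \cdot 1$, and the
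computation above applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mld}]
We first show that $a_i>1$ for all $i \in I_x$. If not, choose $j \in I_x$ with $a_j \le 1$ and
with $b_j$ minimal among such indices. A vector with $\sum b_ic_i<b_j$ involves only indices
with $a_i>1$, so $j$ is admissible. Lemma~\ref{l:compare} then gives $a_j>n/2 \ge 1$, a
contradiction. The same argument applies at each $x_l$, so $a_i>1$ for all $i \in I$.

It follows that $\mld_x(X) = \min_{i \in I_x} a_i$, and that every $j$ which attains this minimum
is admissible. By Lemma~\ref{l:compare}, $\mld_x(X)$ is the dimension of an essential germ.

If $X$ is smooth at $x$, then $\mld_x(X) = n$. Conversely, suppose that $\mld_x(X) = n$, and
choose $j$ as in Proposition~\ref{p:psi}(3). We have $\phi = \delta\psi$. Pairing with $[E_j]$
and taking the coefficient of $q^{e_j}$, we see that $\delta$ divides $1$. Thus
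\[
g \colon Z \times (\C,0) \to (X,x)
\]
is a finite map of degree one from a reduced germ of pure dimension $n$. Since $X$ is normal,
$g$ is an isomorphism. The singular locus of $(X,x)$ is then $\Sing(Z) \times (\C,0)$. As it is
contained in $\{x\}$, it is empty.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

A \emph{normal Stein domain} is a connected sublevel set $X = \{\rho \le 0\}$ of a smooth
strictly plurisubharmonic exhaustion of a normal Stein space, whose boundary is a regular level
set in the smooth locus. It has finitely many singular points. Let us check that it is a
singular Liouville domain.

Near a singular point, add to $\rho$ a small multiple of a cut-off of $\log|z|^2$. Then take the
regularized maximum of the result and $|z|^2 - C$, for a large constant $C$. The new function is
strictly plurisubharmonic, equals $\rho$ away from the point, and equals $|z|^2 - C$ close to it.
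After doing this at all singular points, $d^c\rho$ makes the complement of small balls a Liouville
cobordism from the links to $\partial X$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $X$ is smooth there is nothing to prove. Assume that no proper germ at a singular point is
essential. The same then holds at every $x_l$, since the link of a smooth point is a sphere.
Near $x_l$, the pull-back of $dz_1 \wedge \dots \wedge dz_n$, for general linear coordinates,
defines a canonical divisor on the resolution. Its nonexceptional components have zero class on
the link. Hence $X$ is numerically $\Q$-Gorenstein. By Theorem~\ref{t:mld}, $\mld_{x_l}(X)$ is the
dimension of an essential germ, so it equals $n$. By the same theorem, $X$ is smooth at $x_l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Part (1) is immediate. For (2), let $\partial_-W$ be the union of the links. The rational homology
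of a Stein space vanishes in degrees above its complex dimension \cite{Nar67}. So for $0<p<n/2$,
Lefschetz duality gives
\[
H^{2p}(W,\partial X) \cong H_{2n-2p}(W,\partial_-W) \cong H_{2n-2p}(X) = 0 .
\]
Thus $H^{2p}(W)$ injects into $H^{2p}(\partial X) = 0$. The exact sequence
\[
H^{2p}(W) \to H^{2p}(\partial_-W) \to H^{2p+1}(W,\partial_-W) \cong H^{2p+1}(X)
\]
now shows that $H^{2p}(\partial_-W) = 0$. Hence no proper germ is essential.

For (3), the link of a smooth point is the standard sphere. Conversely, let $L \subset \C^n$ be a
rational homology sphere of contact type. Since $H^1(L;\R) = 0$, its local Liouville form extends
to a primitive $\lambda$ of the symplectic form that is standard at infinity. By Stokes' theorem,
the Liouville field points out of the compact region bounded by $L$. The region between $L$ and a
large sphere is therefore a Liouville cobordism from $L$ to the standard sphere. Replacing
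$\lambda$ by $-\lambda$ if the coorientations differ, we can attach the singularity along $L$ and
apply (1).
\end{proof}

\section{CR geometry}

Essential germs are detected by coherent cohomology. Let $X'$ be a small open Stein neighborhood
of a normal isolated singularity $x$, cut out by a ball.

\begin{lem}
\label{l:Hodge}
If $0<p<n/2$ and $H^p(X' \setminus \{x\},\Omega^p) = 0$, then no germ of codimension $p$ at $x$ is
essential.
\end{lem}

\begin{proof}
The group in the statement equals $H^{p+1}_{\{x\}}(X',\Omega^p)$, so it is unchanged if we shrink
$X'$. We may thus assume that a given germ $S$ of codimension $p$ is closed in $X'$. Put
$Y' = \pi^{-1}(X')$. Integration over the strict transform of $S$ is a closed $(p,p)$-current. It
defines a class in $\mathbb H^{2p}(Y',\Omega^{\ge p})$, and hence a class
\[
\zeta \in \mathbb H^{2p}(Y',\Omega^{\ge p}(\log D))
\]
whose image in $H^{2p}(L;\C)$ is $[S]$.

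Steenbrink's vanishing theorem \cite{Ste85} says that $R^l\pi_*\big(\Omega^m(\log D)(-D)\big) = 0$
for $l+m>n$. Taking $l = m = n-p$ and applying Serre duality, we get
$H^p_c(Y',\Omega^p(\log D)) = 0$. Since $D$ is compact, the restriction
\[
H^p(Y',\Omega^p(\log D)) \to H^p(Y' \setminus D,\Omega^p) = 0
\]
is then injective. So $\zeta$ comes from $\mathbb H^{2p}(Y',\Omega^{\ge p+1}(\log D))$. This
implies that $[S]$ lies in the step $F^{p+1}$ of the Hodge filtration of the mixed Hodge structure
on $H^{2p}(L)$ \cite{Ste83}. By \eqref{eq:GM}, this structure is a quotient of $H^{2p}(D)$, so its
weights are at most $2p$. A rational class in $F^{p+1}$ must therefore vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:CR}]
By \cite{BdM75,HL75} and normalization, $M$ bounds a normal Stein space $X$ with isolated
singularities. For any such filling, Yau's theorem \cite{Yau81} gives
\[
\dim H^{p,p}_\KR(M) = \sum_{x \in \Sing X} \dim H^{p+1}_{\{x\}}(X,\Omega_X^p)
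\qquad\text{for } 1 \le p \le n-2 .
\]
As $n \ge 3$, this range includes $0<p<n/2$. If $M$ has a smooth filling, then these groups
vanish. Conversely, if they vanish, then $X$ has no proper essential germ by Lemma~\ref{l:Hodge}.
Removing a thin collar from $X$ gives a normal Stein domain that contains all the singular points.
Its boundary is contactomorphic to $M$ by Gray's theorem, so it is smooth by Theorem~\ref{t:main}.
\end{proof}

De Fernex and Tu introduce in \cite[Section~5]{dFT16} a relation called cohomological CR
deformation equivalence. They conjecture that a link equivalent to the round sphere comes from a
smooth point. The relation preserves the contact structure and the dimensions of the groups in
Theorem~\ref{t:CR}. Hence, in dimension at least $5$, every CR manifold equivalent to the round
sphere bounds a Stein manifold, whether or not it is given as a link.

\section{Examples and a remaining question}

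The condition in Theorem~\ref{t:main} cannot be omitted for any $n \ge 3$, even when $X$ is a small
neighborhood of a single point.

\begin{eg}
\label{e:scroll}
For $n \ge 3$, let $\Sigma \subset \P^1 \times \P^{n-1}$ be the smooth divisor
$u_0v_0 + u_1v_1 = 0$. Let $X$ be the normal cone over $\Sigma$, polarized by $\O(1,1)$. Its link
$L$ is the prequantization circle bundle of $\Sigma$. This bundle is also the contact boundary of the
affine variety $(\P^1 \times \P^{n-1}) \setminus \Sigma$ (cf.\ \cite{BC01}). On that variety,
\[
\rho = \log\frac{|u|^2\,|v|^2}{|u_0v_0+u_1v_1|^2}
\]
is a strictly plurisubharmonic exhaustion. Its critical set is the $2$-sphere
$v = (\overline u_0 : \overline u_1 : 0 : \dots : 0)$, a Morse--Bott minimum. A small perturbation
has two critical points, of indices $0$ and $2<n$. So $L$ is subcritically fillable. However, $X$ is
singular, and the cone over a fiber of $\Sigma \to \P^1$ is an essential divisor. Indeed, $H^2(L)$ is
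the quotient of $H^2(\Sigma)$ by the polarization, and the fiber has nonzero image in it.
\end{eg}

The next example shows that the lower bound in Theorem~\ref{t:mld} can be attained, in the sense
that $\mld_x(X) = (n+1)/2$.

\begin{eg}
Let $G$ be a general hyperplane section of $\Gr(2,5) \subset \P^9$, and let $\Sigma$ be a general
hyperplane section of $G$. The dual variety of $G$ is not a hypersurface, so $G \setminus \Sigma$ is
subcritical by a theorem of Biran and Jerby \cite{BJ13}. The variety $\Sigma$ is a Fano fourfold of
index $3$. The cone over $\Sigma$ is thus a Gorenstein singularity of dimension $5$, with split link
and minimal log discrepancy $3$.
\end{eg}

The links in these examples are not spheres, and our argument does not settle the following problem.

\begin{question}
Is every normal Stein domain bounded by the standard contact sphere smooth, in every dimension?
\end{question}

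Let $X$ be such a domain. The proof of Corollary~\ref{c:main}(2) shows that $H^{2p}(W) = 0$ for
$0<p<n/2$. Together with \eqref{eq:GM}, this implies that all rational Chern classes of the links
vanish. In particular, Theorem~\ref{t:mld} applies with no further assumption. A singular point of $X$
would have $\mld_x(X) = n-p$ for an integer $p$ with $0<p<n/2$, and it would lie on an essential germ
of codimension $p$. The groups $H^{2p+1}(X;\Q)$ and $H^{p,p}_\KR(\partial X)$ would both be nonzero.
For a positive answer it would suffice to show, in the setting of Theorem~\ref{t:mld}, that the link
of a singular point has a nonzero rational Chern class.

\end{document}
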